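\documentclass[letterpaper,10pt]{article}
\usepackage{amsthm,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}

\newcommand{\Prob}[1]{\Pr\left[#1\right]}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\hd}{\widehat{d}}

\title{Vertex Percolation and Long Cycles in Expanders\\ and Vertex-Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a $d$-regular graph on $n$ vertices, and delete each vertex
independently with probability at most $n^{-\alpha}$. We prove that if $G$ is
an expander, even a very weak one, or if $G$ is any connected vertex-transitive
graph, then with high probability the surviving graph has a cycle of length at
least $(1-d^{-c})n$. Here $c>0$ depends only on $\alpha$, and $d$ need only
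exceed a constant depending on $\alpha$. With no deletions, this gives an
asymptotic form of the Lov\'asz conjecture whenever the degree tends to
infinity, however slowly. We go on to show that every connected
vertex-transitive graph on $n\geq3$ vertices, whatever its degree, has a cycle
of length $\Omega(n)$. Finally, for regular graphs with edge expansion of order
$d$, we show that an almost spanning cycle is still present when vertices
survive with probability as small as $C/d$.
\end{abstract}

\section{Introduction}
Ben-Shimon and Krivelevich \cite{BK} showed that when each vertex of a bounded
degree expander fails with probability $n^{-\alpha}$, almost all of the graph
stays in one component. In this paper we show that for regular graphs of large
degree, almost all of it stays on one \emph{cycle}. The proof needs so little
expansion that it applies to all connected vertex-transitive graphs of large
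degree. It also leads to a linear bound, for all degrees, in Lov\'asz's problem
on long paths and cycles in such graphs.

\subsection{Notation}
Graphs are finite and simple, and $G=(V,E)$ has $n$ vertices. For
$U\subseteq V$, let $N(U)$ be the set of vertices outside $U$ with a neighbor
in $U$, and let $e(U,V\setminus U)$ be the number of edges leaving $U$. The
graph is a \emph{$\beta$-expander} if $|N(U)|\geq\beta|U|$ whenever
$|U|\leq n/2$. In a vertex-transitive graph, $|B(r)|$ is the size of a ball of
radius $r$. A \emph{walk} is a sequence of vertices in which consecutive terms
are equal or adjacent. We identify it with the subgraph that it traces, and
``disjoint'' always means vertex-disjoint.

As in \cite{BK}, each vertex is deleted independently with probability $p$. The
set of deleted vertices is $R$, the set of survivors is $\hV$, and
$\hG=G[\hV]$. The value $p=0$ is allowed.

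\subsection{Motivation}
Our starting point is the following result.

\begin{thm}[Ben-Shimon and Krivelevich \cite{BK}]\label{t:BK}
Fix $\alpha,\beta>0$, let $p=n^{-\alpha}$, and let $G$ be a $\beta$-expander of
bounded degree. With probability tending to $1$, the graph $\hG$ consists of an
expander on $n-o(n)$ vertices and of components of bounded size.
\end{thm}

Theorem \ref{t:BK} was motivated by networks with faulty nodes. A basic demand
on such a network, going back to Alon and Chung \cite{AC}, is that its
surviving nodes can be arranged in a long path or ring. Expansion yields a
cycle through a fraction of the vertices, but this fraction is small when
$\beta$ is. One would like to know when the cycle can be almost spanning, and
how much expansion this really takes.

The second question is hard even without faults. Lov\'asz asked in 1969 whether
every connected vertex-transitive graph has a Hamilton path. These graphs range
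from expanders to thickened cycles, and for over forty years the best general
lower bound on their longest cycle was Babai's $\sqrt{3n}$ \cite{Babai79}.

\subsection{Main results}
\begin{thm}\label{t:main}
Let $0<\alpha\leq1$ and $c=\alpha/360$. There is $d_0=d_0(\alpha)$ such that
the following holds. Let $G$ be $d$-regular with $d\geq d_0$, and suppose that
at least one of these conditions is met:
\begin{enumerate}
\item $G$ is a $\beta$-expander with $\beta\geq d^{-c}$;
\item $e(U,V\setminus U)\geq d|U|^{1-c}$ whenever $d/2\leq|U|\leq n/2$;
\item $G$ is connected and vertex-transitive.
\end{enumerate}
If $p\leq n^{-\alpha}$, then with probability at least $1-n^{-\alpha/2}$ the
graph $\hG$ has a cycle of length at least $(1-d^{-c})n$.
\end{thm}

No relation between $d$ and $n$ is assumed. The dependence of $d_0$ on $\alpha$
is necessary. To see this, replace each vertex of a long cycle by $d/2$ copies.
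If $\alpha d<2$ and $p=n^{-\alpha}$, then typically all components of $\hG$
have $o(n)$ vertices. Without deletions we can treat every degree.

\begin{thm}\label{t:linear}
There is an absolute constant $c>0$ such that every connected
vertex-transitive graph on $n\geq3$ vertices has a cycle of length at least
$cn$.
\end{thm}

Under stronger expansion, almost all vertices may be deleted.

\begin{thm}\label{t:sparse}
For all $\phi,\varepsilon>0$ there is $C$ such that the following holds. Let
$G$ be $d$-regular with $e(U,V\setminus U)\geq\phi d|U|$ whenever
$|U|\leq n/2$. If $1-p\geq C/d$, then with probability at least $1-\varepsilon$
the graph $\hG$ has a cycle of length at least $(1-\varepsilon)|\hV|$.
\end{thm}

The order $1/d$ is optimal, since below $1/d$ the exploration of a component is
dominated by a subcritical branching process.

All three theorems rest on one deterministic property. A
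\emph{$(b,\ell)$-route} in $G$ is a randomly chosen walk $W$, with at most
$\ell$ vertices and an otherwise arbitrary distribution, such that
\begin{itemize}
\item the matrix $P(u,v)=n\Prob{W\hbox{ starts at }u\hbox{ and ends at }v}$ is
doubly stochastic, with all entries at most $1/b$;
\item $\Prob{v\in W}\leq\ell/n$ for every $v\in V$.
\end{itemize}
A \emph{$K$-chain} for this route is a partition $V=V_1\cup\dots\cup V_m$ with
\[
|V_i|\geq b/K\qquad\hbox{and}\qquad P(u,v)\geq\frac1{Kb}
\quad\hbox{for }u\in V_i,\ v\in V_k,\ |i-k|\leq1.
\]
Since $P$ is stochastic, we have $b\leq n$ and $|V_i|\leq Kb$. We call $G$
\emph{$(d,\delta)$-routable} if there is $b_*\geq d/4$ such that $G$ has a
$(b,b^\delta)$-route for every $d^{1/4}\leq b\leq b_*$, and the route for
$b=b_*$ has a $b_*^\delta$-chain.

\begin{thm}\label{t:route}
Let $0<\alpha\leq1$, $\delta=\alpha/40$ and $0\leq\varepsilon\leq1/100$, and
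let $d$ be sufficiently large in terms of $\alpha$. Let $G$ be
$(d,\delta)$-routable, with maximum degree at most $d$ and average degree at
least $(1-\varepsilon)d$. If $p\leq n^{-\alpha}$, then with probability at
least $1-n^{-\alpha/2}$ the graph $\hG$ has a cycle of length at least
$(1-50\varepsilon-d^{-\delta/9})n$.
\end{thm}

It is easy to cover most of $G$ by paths on about $d^{1/4}$ vertices. The
difficulty is to join them. For this we set aside a sparse network with many
levels. The ends of the paths climb from level to level, and paths merge on the
way without closing a cycle. The levels thin out geometrically, much faster
than their links grow in length. The losses caused by colliding links therefore
form a convergent series, and no factor $\log n$ appears. At the scale $b_*$, a
ladder running along the chain joins the paths that remain.

\subsection{Related work}
Vertex percolation on regular expanders near survival probability $1/d$ is
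studied in \cite{Kri,DKM}. For edge percolation under weak isoperimetric
assumptions, see \cite{HST}.

Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS}
proved that sufficiently strong expanders are Hamiltonian. For weak regular
expanders, Letzter, Methuku and Sudakov \cite{LMS} found almost spanning cycles
when the degree is at least a power of $\log n$. The work closest to Theorem
\ref{t:main} is that of Christoph, Hunter and Sudakov \cite{CHS}, who use
random vertex sampling to obtain almost spanning cycles in expanders and
vertex-transitive graphs of at least polylogarithmic degree.

Babai's bound was improved by DeVos \cite{DeVos} and in several later papers,
including \cite{NSTW}, which gives $\Omega(n^{9/14})$. The strongest bounds
that we know of are $n^{2/3-o(1)}$, by Buci\'c, Christoph, Pokrovskiy and
Steiner \cite{BCPS}, and $n^{1-o(1)}$, by Li and Methuku \cite{LM}. Our
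accounts of \cite{BCPS,LM} and of the cycle results in \cite{CHS} are from
memory, and no proof below depends on them.

Several ingredients are borrowed. Reserving a linking structure in advance is
central to \cite{DMMPS}. Building paths from matchings between random layers is
standard, see \cite{LMS}. Averaging over geodesics in a transitive graph is as
in \cite{BS}. As we recall it, \cite{LM} already joins random short paths by
means of the Local Lemma, and combines the structure theorem of \cite{TT} with
Babai's contraction lemma \cite{Babai77}. We use these ideas in Lemma
\ref{l:embed} and Section \ref{ss:small}. The main new ingredient is the
multilevel network of Lemma \ref{l:funnel} and Proposition \ref{p:network}.

\subsection{Organization of paper}
Section \ref{s:proof} proves Theorem \ref{t:route}. Section \ref{s:apps}
constructs routes in expanders and in vertex-transitive graphs, and deduces
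Theorems \ref{t:main} and \ref{t:linear}. Section \ref{s:sparse} proves Theorem
\ref{t:sparse}, and Section \ref{s:conc} lists some open problems.

\section{Proof of Theorem \ref{t:route}}\label{s:proof}
We will draw auxiliary graphs inside $G$. Their vertices and edges are called
\emph{nodes} and \emph{links}. A \emph{network} in $G$ is a graph $H$, together
with a location $\bar x\in V$ for each node $x$ and a walk between $\bar x$ and
$\bar y$ for each link $xy$, such that links with no common node have disjoint
walks. Links that share a node may overlap freely.

\begin{lem}\label{l:lift}
If a network in $G$ contains a cycle with $k\geq12$ links, then $G$ has a cycle
of length at least $k/3$.
\end{lem}
\begin{proof}
Let $W_1,\dots,W_k$ be the walks in cyclic order, and put
$h=\lfloor k/2\rfloor$. The graphs $W_1\cup\dots\cup W_{h-1}$ and
$W_{h+1}\cup\dots\cup W_{k-1}$ are connected and disjoint, and each meets both
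of the disjoint walks $W_k$ and $W_h$. In each of the two graphs take a
shortest path from $W_k$ to $W_h$, and close these paths into a cycle inside
$W_k$ and $W_h$. The first path starts with an edge of $W_1$ and ends with an
edge of $W_{h-1}$, and the index changes by at most one from each edge to the
next. So it has at least $h-1\geq k/3$ edges.
\end{proof}

Let $X$ be a set of nodes of a graph $H$. For a nonempty family $M$ of disjoint
pairs in $X$, let $H+M$ be the multigraph obtained by adding these pairs as new
links. We call $X$ \emph{closable} in $H$ if, for every such $M$, there is a
cycle in $H+M$ that contains all of $M$ and no other node of $X$. Here two
parallel links count as a cycle.

Our first example is the \emph{ladder} of length $k$. Its nodes are
$a_i,a_i',z_i$ for $1\leq i\leq k$, and two nodes are adjacent when their
indices differ by at most one. Its maximum degree is at most $8$. The nodes
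$z_i$ are its \emph{ports}.

\begin{lem}\label{l:ladder}
The set of ports of a ladder is closable.
\end{lem}
\begin{proof}
We maintain a family of disjoint paths, starting with $M$. Before step $i$,
every end of a path is $a_i$, $a_i'$, or a port of index at least $i$. If
$a_i,a_i',z_i$ are all ends, then two of them lie on different paths, and we
join those two. At most two ends of index $i$ now remain. If $i<k$, extend them
to distinct nodes among $a_{i+1},a_{i+1}'$. After step $k$ there are at most
two ends in total. So there is a single path, and we join its ends.
\end{proof}

To draw a ladder in $G$ we use the following form of the Local Lemma; see
\cite[Chapter 5]{AS}, and \cite{HSS} for the last assertion.

\begin{lem}\label{l:LLL}
Consider finitely many bad events, each determined by some of a family of
independent variables. For an event $\mathcal A$, let $w(\mathcal A)$ be the
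sum of the probabilities of the bad events sharing a variable with it. If
$w(\mathcal A)\leq1/4$ for every bad event, then the event $\mathcal G$ that no
bad event occurs has positive probability. Moreover,
$\Prob{\mathcal A\mid\mathcal G}\leq2\Prob{\mathcal A}$ for every event with
$w(\mathcal A)\leq1/4$.
\end{lem}

Let $W$ be a $(b,\ell)$-route with a $K$-chain $V_1,\dots,V_m$. Write $W(u,v)$
for $W$ conditioned to start at $u$ and end at $v$. For $|i-k|\leq1$, let
$W_{ik}$ be $W(u,v)$ with $u\in V_i$ and $v\in V_k$ independent and uniform.
Each such pair $(u,v)$ has probability at most $K^2/b^2\leq K^3P(u,v)/b$.
Hence, for every vertex $w$,
\begin{equation}\label{e:load}
\sum_{|i-k|\leq1}\Prob{w\in W_{ik}}\leq\frac{K^3n}{b}\Prob{w\in W}
\leq\frac{K^3\ell}{b}.
\end{equation}
Given a positive integer $h$, draw the ladder of length $hm$ at random as
follows. The nodes with index in $((i-1)h,ih]$ receive independent uniform
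locations in $V_i$. Each link $xy$, oriented arbitrarily, is drawn as
$W(\bar x,\bar y)$, using its own independent random seed. From now on
$\eta=10^{-4}$.

\begin{lem}\label{l:embed}
Suppose that $hK^3\ell^2/b\leq\eta$, and that $R\subseteq V$ is a fixed set
with $\Prob{W_{ik}\hbox{ meets }R}\leq\eta$ whenever $|i-k|\leq1$. Then the
event $\mathcal G$ that the drawing is a network in $G-R$ has positive
probability. Conditioning on $\mathcal G$ at most doubles the probability of
any event determined by at most four nodes and the links between them.
\end{lem}
\begin{proof}
The bad events are that a given link meets $R$, and that two given links with
no common node meet. Two such links are independent. At most $24h$ links are
drawn from a given $V_i$ to a given $V_k$. By \eqref{e:load}, the expected
number of links through any vertex is therefore at most $24hK^3\ell/b$. So the
bad events involving a given node have total probability at most
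$8(\eta+24hK^3\ell^2/b)\leq200\eta$. Every bad event involves at most four
nodes and $800\eta<1/4$, so Lemma \ref{l:LLL} applies.
\end{proof}

The ports of this ladder may be far too sparse for our needs. The next lemma
allows a closable set to grow by a constant factor. Its only hypotheses are
degree bounds, so it needs no short cycles in $G$.

\begin{lem}\label{l:funnel}
Let $0<\tau<1$, and let $D$ be sufficiently large in terms of $\tau$. Let $Y$
be closable in $H$, and let $X$ be a set of new nodes. Let $F$ be a bipartite
graph between $X$ and $Y$ with $e(F)$ links, whose degrees are at most $D$ in
$X$ and at most $1.2D$ in $Y$. Then some $X'\subseteq X$ is closable in
$H\cup F[X'\cup Y]$, consists of nodes of degree at least $\tau D$, and
satisfies
\[
|X\setminus X'|\leq\frac{|X|-e(F)/D}{1-\tau}+\frac{|X|}{D}.
\]
\end{lem}
\begin{proof}
Discard the nodes of $X$ of degree below $\tau D$, and keep every other node
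$x$ independently with probability $\deg(x)/D$. In either case $x$ is lost with
probability at most $(1-\deg(x)/D)/(1-\tau)$. The \emph{load} of $y\in Y$ is
the sum of $1/\deg(x)$ over its kept neighbors $x$. It has mean at most $1.2$,
and it is a sum of at most $1.2D$ independent terms, each at most $1/(\tau D)$.
By Hoeffding's inequality it exceeds $5/4$ with probability
$e^{-\Omega(\tau^2D)}$. Discard also all neighbors of nodes whose load exceeds
$5/4$. This removes any given $x$ with probability at most $1/D$. Some outcome
thus gives a set $X'$ of the required size in which all loads are at most
$5/4$.

Let $M$ be a nonempty family of disjoint pairs in $X'$. In each pair, call one
node \emph{active} and the other \emph{passive}, uniformly at random. Call each
$y\in Y$ \emph{single} with probability $2/3$, and \emph{double} otherwise. All
these choices are independent. We require that
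\begin{itemize}
\item each $x\in X'$ has at least $0.66\deg(x)$ single neighbors and at least
$0.33\deg(x)$ double neighbors;
\item for each $y\in Y$, the active nodes contribute at most $0.63$ to its
load, and so do the passive nodes.
\end{itemize}
The contributions in the second item have mean at most $5/8$. Each requirement
therefore fails with probability $e^{-\Omega(\tau^2D)}$, and it shares
variables with $O(D^2)$ others. By Lemma \ref{l:LLL}, all of them can be met.

Spread one unit from each passive node evenly over its single neighbors, and
one unit from each active node evenly over its double neighbors. A single node
receives less than $1$, and a double node less than $2$. By integrality of
flows, we can join the passive nodes to distinct single neighbors, and the
active nodes to double neighbors, using each double node at most twice.

Each pair has only one active node. So these links, together with $M$, form
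disjoint paths, each containing one or two pairs of $M$ and having both ends in
$Y$. Let $M'$ be the family of their pairs of ends. There is a cycle in $H+M'$
through all of $M'$ and no other node of $Y$. Replacing each pair of $M'$ by
its path gives the required cycle.
\end{proof}

We now stack many such steps below a ladder. Until the end of this section,
implicit constants depend only on $\delta$.

\begin{prop}\label{p:network}
Let $0<\delta\leq1/40$, let $s$ be sufficiently large in terms of $\delta$, and
let $b_*\geq2s^2$. Suppose that $G$ has a $(b,b^\delta)$-route for every
$s^2\leq b\leq b_*$, and that the route $W$ for $b_*$ has a $b_*^\delta$-chain.
Let $R\subseteq V$ be a fixed set with
\begin{equation}\label{e:R}
|R|\leq b_*^{-6\delta}n\qquad\hbox{and}\qquad
\Prob{W_{ik}\hbox{ meets }R}\leq\eta\quad\hbox{for }|i-k|\leq1.
\end{equation}
\begin{enumerate}
\item Let $X_0$ be a set of $\lfloor n/s\rfloor$ nodes with independent uniform
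locations in $V$. There is a random network in $G-R$ with a closable set
$Y_0\subseteq X_0$ such that $\E|X_0\setminus Y_0|=O(s^{-\delta})|X_0|$. The
set $Z$ of vertices on its walks satisfies $\E|Z|=O(s^{-\delta})n$.
\item Some network in $G-R$ contains a cycle with at least $n/s^2$ links.
\end{enumerate}
\end{prop}
\begin{proof}
Put $n_0=\lfloor n/s\rfloor$, $n_{j+1}=\lceil n_j/1.1\rceil$ and $s_j=n/n_j$.
Let $J$ be the last index with $s_J^2\leq b_*$. For $j\leq J$ we have
$n_j\geq\sqrt n\geq s$, so $1.05\leq s_{j+1}/s_j\leq1.1$. In particular
$J\geq1$ and $b_*=\Theta(s_J^2)$.

\medskip\noindent\emph{The random drawing.}
Draw the ladder as above, with $h=\lceil b_*^{3/4}\rceil$ and
$K=\ell=b_*^\delta$. The hypotheses of Lemma \ref{l:embed} hold. Independently,
for $0\leq j\leq J$, let $X_j$ be a set of $n_j$ nodes with independent uniform
locations.

For $j<J$, let $W^j$ be an $(s_j^2,s_j^{2\delta})$-route with matrix $P_j$, and
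put $D_j=\sqrt{s_j}$. Given the locations, make each pair $x\in X_j$,
$y\in X_{j+1}$ a link of \emph{level $j$} independently with probability
\[
D_j\,s_{j+1}\,P_j(\bar x,\bar y)\leq1,
\]
and draw it as an independent copy of $W^j(\bar x,\bar y)$. Since $P_j$ is
doubly stochastic, a given pair is a link with probability $D_j/n_{j+1}$, even
given the location of one of its nodes. Given that it is a link, its walk has
the law of $W^j$. The degrees in level $j$ are thus binomial, with mean $D_j$
in $X_j$ and mean $D_jn_j/n_{j+1}\leq1.1D_j$ in $X_{j+1}$.

Each $x\in X_J$ receives one link of \emph{level $J$}. If $\bar x\in V_i$, then
$x$ chooses uniformly one of the $h$ ports $z$ assigned to $V_i$, and $xz$ is
drawn as $W(\bar x,\bar z)$. This walk has the law of $W_{ii}$, with $i$ chosen
with probability $|V_i|/n\leq Kb_*/n$. By \eqref{e:load}, it contains a given
vertex with probability at most $b_*^{5\delta}/n$. The links of the ladder are
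given level $J+1$.

\medskip\noindent\emph{Collisions.}
The expected number of links through a given vertex is at most
$s_j^{2\delta-1/2}$ in level $j<J$. It is at most $b_*^{5\delta}/s_J$ in level
$J$, and at most $24hb_*^{4\delta-1}$ in the ladder. Summing a geometric
series, for $j\leq J$ and $v\in V$ we get
\begin{equation}\label{e:through}
\E[\hbox{number of links of level at least $j$ through $v$}]
=O\bigl(s_j^{8\delta-1/2}\bigr).
\end{equation}

A link of level $j\leq J$ is \emph{spoiled} if it meets $R$, or if it meets a
link of level at least $j$ with which it shares no node. Potential links on
disjoint pairs of nodes are independent. For links of level $J$, this holds
after fixing the parts $V_i$ and the chosen ports, and the law of the walk
depends only on the part. So the probability that two links are present, share
no node and meet is at most the probability that independent copies of them are
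present and meet.

A link of level $j$ has $O(s_j^{2\delta})$ vertices. By \eqref{e:R} and
\eqref{e:through}, the expected number of spoiled links of level $j$ is at most
the expected number of all links of that level, multiplied by
\begin{equation}\label{e:spoiled}
O\bigl(s_j^{10\delta-1/2}\bigr)+|R|\,b_*^{5\delta}/n=O\bigl(s_j^{-\delta}\bigr).
\end{equation}

From now on, condition on the event $\mathcal G$ of Lemma \ref{l:embed}. This
does not affect the locations in $X_0,\dots,X_J$, the links of level below $J$,
or the choices of ports. Each event counted in \eqref{e:through} and
\eqref{e:spoiled} concerns at most two links. Once all randomness outside the
ladder is fixed, it involves at most four ladder nodes. Both estimates
therefore remain valid, up to a factor $2$.

\medskip\noindent\emph{Selecting the network.}
We define $Y_j\subseteq X_j$ for $j=J,J-1,\dots,0$, and put
$\varepsilon_j=\E|X_j\setminus Y_j|/n_j$. Let $Y_J$ consist of the nodes of
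$X_J$ whose link of level $J$ is unspoiled and whose port is chosen by no other
node. Add these nodes and links to the ladder. By Lemma \ref{l:ladder}, $Y_J$
is closable. A given node shares its port with probability at most
$Kb_*/(s_Jh)=O(b_*^{\delta-1/4})$. Hence $\varepsilon_J=O(s_J^{-\delta})$.

Given $Y_{j+1}$, take the unspoiled links of level $j$ ending in $Y_{j+1}$.
Remove surplus links until the degrees are at most $D_j$ in $X_j$ and at most
$1.2D_j$ in $Y_{j+1}$, and call the result $F_j$. Apply Lemma \ref{l:funnel} to
$F_j$, with $\tau$ defined by $1-\tau=1.05^{-\delta/2}$. Let $Y_j$ be the
closable set obtained, and add it together with its links in $F_j$. We make all
choices by fixed deterministic rules.

The set $Y_{j+1}$ is determined by the locations in $X_{j+1},\dots,X_J$ and the
links of level above $j$. Given these, every $y\in X_{j+1}$ still has
$D_jn_j/n_{j+1}$ links of level $j$ in expectation. So the expected number of
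such links ending in $Y_{j+1}$ is exactly $(1-\varepsilon_{j+1})D_jn_j$. Since
the degrees are binomial, the expected number of surplus links is
$O(n_j\sqrt{D_j})$. Together with \eqref{e:spoiled}, this gives
\[
\E\,e(F_j)\geq\bigl(1-\varepsilon_{j+1}-O(s_j^{-\delta})\bigr)D_jn_j,
\qquad\hbox{and hence}\qquad
\varepsilon_j\leq\frac{\varepsilon_{j+1}}{1-\tau}+O(s_j^{-\delta}).
\]
As $s_j\geq1.05^js$, we conclude that
\[
\varepsilon_0\leq\sum_{j\geq0}1.05^{j\delta/2}\cdot
O\bigl(1.05^{-j\delta}s^{-\delta}\bigr)=O(s^{-\delta}).
\]

No selected link is spoiled and $\mathcal G$ holds, so the selected links and
the ladder form a network in $G-R$. The bound on $\E|Z|$ follows from
\eqref{e:through} with $j=0$. This proves the first statement.

For the second, fix an outcome with $|Y_0|\geq n_0/2$. Every node of $Y_0$ has
at least two neighbors in $Y_1$, and every node of $Y_1$ has at most $1.2D_0$
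neighbors in $Y_0$. We can therefore choose greedily at least
$|Y_0|/(3D_0)\geq n/s^2$ disjoint paths $yxy'$ with $x\in Y_0$ and
$y,y'\in Y_1$. The set $Y_1$ is closable using only links of level at least
$1$, so these paths lie on a common cycle.
\end{proof}

For the rest of the section let $G$ be as in Theorem \ref{t:route}, and put
$s=d^{1/8}$.

\begin{clm}\label{c:R}
The set $R$ of deleted vertices satisfies \eqref{e:R} with probability at least
$1-n^{-\alpha/2}$.
\end{clm}
\begin{proof}
Recall that $d/4\leq b_*\leq n$. By Markov's inequality, the first condition
fails with probability at most $n^{6\delta-\alpha}$. For the second, fix $i,k$
and put $q(v)=\Prob{v\in W_{ik}}$. Then $\sum_vq(v)\leq n^\delta$, and
$q(v)\leq b_*^{4\delta-1}\leq d^{-1/2}$ by \eqref{e:load}. The Chernoff bound
gives
\[
\Pr\Bigl[\sum_{v\in R}q(v)\geq\eta\Bigr]
\leq\bigl(en^{\delta-\alpha}/\eta\bigr)^{\eta\sqrt d}\leq n^{-3}
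\]
for large $d$. There are at most $3n$ pairs $(i,k)$.
\end{proof}

Fix such an $R$, and apply Proposition \ref{p:network}. It remains to cover the
rest of the graph by paths that can be attached to $Y_0$.

\begin{lem}\label{l:cover}
For some outcome of the network, $G-R-Z$ contains disjoint paths, each with at
least two vertices, covering at least $(1-50\varepsilon-d^{-\delta/9})n$
vertices. Their ends can be assigned distinct nodes of $Y_0$, so that each end
is adjacent to the location of its node.
\end{lem}
\begin{proof}
Call a vertex \emph{poor} if fewer than $d/(2s)$ nodes of $Y_0$ are located at
its neighbors. At most $10\varepsilon n$ vertices have degree below $0.9d$. By
Chebyshev's inequality, any other vertex has fewer than $3d/(4s)$ nodes of
$X_0$ at its neighbors with probability $O(s/d)$. At most $4s|X_0\setminus Y_0|$
vertices have $d/(4s)$ or more nodes of $X_0\setminus Y_0$ at their neighbors.
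So we may fix an outcome in which $R$, $Z$ and the poor vertices together number
at most $(10\varepsilon+O(s^{-\delta}))n$.

After removing them, at least $(1/2-\theta)dn$ edges remain, where
$\theta=11\varepsilon+O(s^{-\delta})$. Now repeatedly remove vertices of degree
below $d/4$. If $k$ vertices are removed in this way, then
$(1/2-\theta)dn-kd/4\leq(n-k)d/2$, so $k\leq4\theta n$. Let $G'$ be the
remaining graph, and put $\mu(v)=\deg_{G'}(v)/d\in[1/4,1]$. Then
\[
n':=\sum_{v\in V(G')}\mu(v)\geq(1-4\theta)n.
\]

Let $L=\lfloor d^{1/4}\rfloor$. Independently place each vertex $v$ of $G'$ in
at most one of the layers $U_1,\dots,U_L$, choosing each layer with probability
$\mu(v)/L$. Give an edge $uv$ of $G'$ the weight
$L/(d\mu(u)\mu(v))\leq16L/d$. Given that $u\in U_i$, the total weight from $u$
to a specified neighboring layer has mean $1$ and variance at most $16L/d$.

Between $U_i$ and $U_{i+1}$, reduce the weights until every vertex carries at
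most $1$. This leaves a fractional matching of expected weight at least
$(1-8\sqrt{L/d})\,n'/L$. As the graph between the two layers is bipartite, it
has a matching at least as large. In expectation this matching misses at most
$8\sqrt{L/d}\cdot n'/L$ vertices of $U_i$. Following the matchings from $U_1$,
we get disjoint paths through all $L$ layers, whose expected number is at least
\[
\bigl(1-8L^{3/2}d^{-1/2}\bigr)\,n'/L\geq\bigl(1-8d^{-1/8}\bigr)\,n'/L.
\]

Let every vertex of $U_1\cup U_L$ pick a uniform node of $Y_0$ located at one
of its neighbors. Given that $v$ picks $x$, the expected number of other
vertices picking $x$ is at most $d\cdot(2/L)\cdot(2s/d)=O(d^{-1/8})$. Discard
every path with an end whose pick is shared. In expectation the remaining paths
cover $(1-O(d^{-1/8}))n'\geq(1-44\varepsilon-O(d^{-\delta/8}))n$ vertices.
\end{proof}

Let $M$ be the family of pairs of nodes assigned to these paths. As $Y_0$ is
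closable, $M$ is completed to a cycle by node-disjoint paths of the network,
each with at least one link. For each such path, the union of its walks is a
connected subgraph of $G[Z]$, and these subgraphs are pairwise disjoint. In each
of them take a path, possibly a single vertex, between the locations of the two
end nodes. Together with the paths of Lemma \ref{l:cover}, these form a cycle
in $G-R=\hG$. Theorem \ref{t:route} is proved.\qed

\section{Applications to expanders and vertex-transitive graphs}\label{s:apps}
In Sections \ref{ss:exp} and \ref{ss:trans} we put $c=\delta/9$ and assume that
$d$ is large in terms of $\delta$. We show that the three families in Theorem
\ref{t:main} are $(d,\delta)$-routable. That theorem then follows from Theorem
\ref{t:route} with $\varepsilon=0$.

\subsection{Expanders}\label{ss:exp}
Let $Q$ be a symmetric stochastic matrix that vanishes on pairs of distinct
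non-adjacent vertices. Run the corresponding Markov chain for $t$ steps from a
uniform vertex. Each of its positions is uniform, so this is a $(b,t+1)$-route
as soon as all entries of $Q^t$ are at most $1/b$. If all entries lie in
$[1/(2n),3/(2n)]$, we may take $b=n/2$, and then the partition with one part is
a $4$-chain. We use $b_*=n/2$ in both propositions below.

\begin{prop}\label{p:vertex}
Let $G$ be a $\beta$-expander on $n\geq d/2$ vertices with maximum degree at
most $d$, where $\beta\geq d^{-c}$. Then $G$ is $(d,\delta)$-routable.
\end{prop}
\begin{proof}
We may assume that $\beta\leq1$. Kwok, Lau and Tung \cite{KLT} proved that every
$\beta$-expander of maximum degree at most $d$ then carries a matrix $Q$ as above
whose second largest eigenvalue is $1-\Omega(\beta^2/\log d)$. After replacing
$Q$ by $(I+Q)/2$, we have
\[
|Q^t(u,v)-1/n|\leq\exp\bigl(-\Omega(\beta^2t/\log d)\bigr).
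\]
For $d^{1/4}\leq b\leq n/2$, the right-hand side is at most $1/(4b)$ for some
$t=O(d^{2c}\log d\log b)=O(b^{8\delta/9}\log^2b)$. Thus $t+1\leq b^\delta$.
\end{proof}

\begin{prop}
Let $G$ be $d$-regular, with $e(U,V\setminus U)\geq d|U|^{1-c}$ whenever
$d/2\leq|U|\leq n/2$. Then $G$ is $(d,\delta)$-routable.
\end{prop}
\begin{proof}
Let $Q$ be the lazy simple random walk. Let $\Phi(x)$ be the minimum of
$e(U,V\setminus U)/(2d|U|)$ over nonempty sets with $|U|\leq\min\{x,n/2\}$. A
set of size at most $d/2$ sends out at least $d|U|/2$ edges, so
$\Phi(x)\geq x^{-c}/4$ for all $x\geq1$. Morris and Peres \cite{MP} proved
that, for $\xi>0$,
\[
|nQ^t(u,v)-1|\leq\xi\qquad\hbox{whenever}\qquad
t\geq1+\int_4^{4n/\xi}\frac{4\,dx}{x\,\Phi(x)^2}.
\]
Given $d^{1/4}\leq b\leq n/2$, take $\xi=n/(4b)$. Then
$|Q^t(u,v)-1/n|\leq1/(4b)$ for some $t=O(b^{2c}/c)$, and $t+1\leq b^\delta$.
\end{proof}

\subsection{Vertex-transitive graphs}\label{ss:trans}
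Here we follow the growth of balls until it first slows down. Before that
scale, fast growth provides routes. At that scale, slow growth provides a
chain.

\begin{lem}\label{l:trans}
Let $G$ be connected and vertex-transitive, let $r_0$ be a positive integer,
and put $K=20^{2/\delta}$. Let $r_*$ be the least number of the form $20^ir_0$,
$i\geq0$, with $|B(20r_*)|\leq K|B(r_*)|$, and put $b_*=|B(20r_*)|$. Then
\begin{enumerate}
\item $b_*\geq|B(r_0)|\,(r_*/r_0)^{2/\delta}$;
\item $G$ has a $(b,21r_0b^{\delta/2})$-route for every $1\leq b\leq b_*$;
\item $G$ has a $(b_*,21r_*)$-route with a $K$-chain.
\end{enumerate}
\end{lem}
\begin{proof}
The number $r_*$ exists because $G$ is finite. By its minimality,
$|B(r)|\geq|B(r_0)|(r/r_0)^{2/\delta}$ for all $r=20^ir_0\leq r_*$. This gives
the first item.

For a radius $r$, choose $u\in V$ uniformly, then a uniform vertex $v$ within
distance $r$ of $u$, and then a uniform shortest path from $u$ to $v$. The
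matrix $P$ is symmetric, and its nonzero entries equal $1/|B(r)|$. By
transitivity, all vertices are equally likely to lie on the path. So this is a
$(|B(r)|,r+1)$-route. For the second item, take the least $r=20^ir_0$ with
$|B(r)|\geq b$. Either $r=r_0$, or $r/20\leq r_*$ and
$b>|B(r/20)|\geq(r/(20r_0))^{2/\delta}$. In both cases
$r+1\leq21r_0b^{\delta/2}$.

For the third item take $r=20r_*$. Choose a maximal set of centers with
pairwise distances greater than $2r_*$, and assign each vertex to a nearest
center. Each part contains the ball of radius $r_*$ about its center, so it has
at least $b_*/K$ vertices. It is also contained in the ball of radius $2r_*$.

Call two parts adjacent if an edge joins them. This defines a connected graph,
and the cube of a connected graph has a Hamilton path \cite{Sek}. Order the
parts along such a path. Vertices in equal or consecutive parts are then within
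distance $3(4r_*+1)+4r_*\leq20r_*$, so the corresponding entries of $P$ equal
$1/b_*$.
\end{proof}

Apply the lemma with $r_0=1$. Then $b_*>d$ and $r_*\leq b_*^{\delta/2}$. For
$b\geq d^{1/4}$, both $21b^{\delta/2}$ and $K$ are at most $b^\delta$. Hence
every connected vertex-transitive graph of large degree $d$ is
$(d,\delta)$-routable. This finishes the proof of Theorem \ref{t:main}.\qed

\subsection{Vertex-transitive graphs of small degree}\label{ss:small}
Our networks exist for small degrees too, provided that balls grow faster than
quadratically. The remaining graphs are essentially abelian.

For a group $\Sigma$ of automorphisms of $G$, let $G/\Sigma$ be the graph on
its orbits, two orbits being adjacent when some edge joins them. Every vertex
has a neighbor in each orbit adjacent to its own. So we can follow a cycle of
$G/\Sigma$ inside $G$ until a vertex repeats. This shows that a cycle of length
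$k$ in $G/\Sigma$ gives a cycle of length at least $k$ in $G$. We use the
following special case of a structure theorem.

\begin{thm}[Tessera and Tointon \cite{TT}]\label{t:TT}
There are absolute constants $r_1,C_1$ with the following property. Let $G$ be
connected and vertex-transitive, with $|B(r)|\leq r^3$ for some $r\geq r_1$.
Then $\mathrm{Aut}(G)$ has a normal subgroup $\Sigma$ whose orbits have
diameter at most $r$ in $G$. The group induced by $\mathrm{Aut}(G)$ on
$G/\Sigma$ has vertex stabilizers of order at most $C_1$, and it has a
nilpotent subgroup of index and step at most $C_1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{t:linear}]
Suppose that there is a sequence of connected vertex-transitive graphs with
$n\geq3$ in which the longest cycle covers a fraction of the vertices tending
to $0$. Each of them has a cycle, so $n\to\infty$. By Theorem \ref{t:main} with
$p=0$, the degrees are bounded. Pass to a subsequence in which, for every $r$,
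the size $|B(r)|$ is eventually equal to some $\gamma(r)$. Below, ``bounded''
and $\Omega(\cdot)$ refer to this sequence. We reach a contradiction by finding
cycles of length $\Omega(n)$ along a subsequence.

\medskip\noindent\emph{Case 1: $\gamma(r)/r^2$ is unbounded.}
Put $\delta=1/40$ and $K=20^{2/\delta}$. Fix $r_0$ with
$\gamma(r_0)\geq K^3(21r_0)^2/\eta$, and apply Lemma \ref{l:trans}.

Suppose first that $r_*$, and hence $b_*$, is bounded along a subsequence. The
first item of the lemma gives $K^3(21r_*)^2/b_*\leq\eta$. By Lemma
\ref{l:embed} with $h=1$ and $R=\emptyset$, there is a network in $G$ that is a
ladder of length $m\geq n/(Kb_*)$. It contains a cycle with $2m$ links.

Otherwise $r_*\to\infty$, and so $b_*\to\infty$. Then Lemma \ref{l:trans}
supplies the hypotheses of Proposition \ref{p:network}, with $R=\emptyset$ and
a constant $s$ depending only on $r_0$. We obtain a network containing a cycle
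with at least $n/s^2$ links. In both situations Lemma \ref{l:lift} gives a
cycle of length $\Omega(n)$ in $G$.

\medskip\noindent\emph{Case 2: $\gamma(r)=O(r^2)$.}
Apply Theorem \ref{t:TT} with a fixed large $r$. Let $G'=G/\Sigma$, and let
$\Lambda$ be the nilpotent subgroup. The graph $G'$ is connected and has
$\Omega(n)$ vertices, and its balls are no larger than those of $G$. The group
$\Lambda$ has at most $C_1$ orbits on $G'$, so $|\Lambda|=\Omega(n)$.

We claim that the commutator subgroup $[\Lambda,\Lambda]$ has bounded order.
Fix a vertex $o$ of $G'$. Every vertex is within distance $C_1$ of the orbit
$\Lambda o$, so $\Lambda$ is generated by
\[
S=\{g\in\Lambda:\mathrm{dist}(o,go)\leq2C_1+1\}.
\]
Since stabilizers are bounded, there is a constant $C_2$ such that, for each
fixed $k$, eventually $|S^k|\leq C_2k^2$. Pass to a subsequence in which $|S|$
is constant and, after numbering the generators, every word is either
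eventually trivial or eventually nontrivial. The eventually trivial words
define a finitely generated nilpotent group $\Lambda_\infty$ of at most
quadratic growth.

By Bass's formula \cite{Bass}, the growth degree of $\Lambda_\infty$ is
$\sum_i i\rho_i$, where $\rho_i$ is the torsion-free rank of the $i$th quotient
of the lower central series. If $\rho_1=0$, the group is finite. Otherwise the
bound $\sum_i i\rho_i\leq2$ forces $\rho_i=0$ for all $i\geq2$. In both cases
$[\Lambda_\infty,\Lambda_\infty]$ is finite. Finitely generated nilpotent
groups are finitely presented, so $\Lambda$ is eventually a quotient of
$\Lambda_\infty$. This proves the claim.

Let $\Lambda_0$ be generated by $[\Lambda,\Lambda]$ and all vertex stabilizers
in $\Lambda$. Stabilizers of vertices in one orbit have the same image in
$\Lambda/[\Lambda,\Lambda]$, so $\Lambda_0$ is a normal subgroup of bounded
order. Thus $A=\Lambda/\Lambda_0$ is an abelian group of order $\Omega(n)$, and
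it acts freely on the vertices of the connected graph $G''=G'/\Lambda_0$.

Following Babai \cite{Babai77}, take a maximal connected set in $G''$ with no
two vertices in the same $A$-orbit. It meets every orbit, so its translates
partition the vertices of $G''$. Contracting them gives a connected Cayley graph
of $A$. A connected Cayley graph of an abelian group of order at least $3$ is
Hamiltonian (see \cite{CQ}). So $G''$, and with it $G'$ and $G$, has a cycle of
length at least $|A|=\Omega(n)$.
\end{proof}

\section{Large deletion probabilities}\label{s:sparse}
We now prove Theorem \ref{t:sparse}, by finding a nearly regular and almost
spanning expander inside $\hG$. Put $\sigma=1-p$ and $D=\sigma d$. We may assume
that $\phi\leq1$ and $\varepsilon\leq1/400$. In this section asymptotic notation
refers to $D\to\infty$, with $\phi$ and $\varepsilon$ fixed. Note that
$\sigma n\geq D$.

The number $\hd(v)$ of surviving neighbors of $v$ is binomial with mean $D$,
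and it is independent of the fate of $v$. So with probability $1-o(1)$,
\begin{equation}\label{e:typ}
|\hV|=(1+o(1))\sigma n,\qquad\sum_{v\in V}|\hd(v)-D|=o(Dn),\qquad
\sum_{v\in\hV}|\hd(v)-D|=o(D\sigma n).
\end{equation}
Put $\theta=\phi\varepsilon/16$ and $\zeta=\theta/40$. A \emph{split} is a
partition $\hV=A\cup S\cup B$ with no edges between $A$ and $B$, in which
$|A|,|B|\geq\varepsilon\sigma n$ and $|S|\leq\zeta\sigma n$.

\begin{lem}\label{l:split}
With probability $1-o(1)$ there is no split.
\end{lem}
\begin{proof}
Call a pair of sets $A',B'\subseteq V$ \emph{balanced} if
$|A'|,|B'|\geq\varepsilon n/4$ and $|A'\cup B'|\geq(1-\theta)n$. Let
$\nu(A',B')$ be the largest number of disjoint paths in $\hG$ from $A'$ to
$B'$, each with one or two vertices.

Fix a balanced pair, and suppose for the moment that vertices survive with
probability $\sigma/2$. We claim that $\E\nu\geq\theta\sigma n/16$. This is
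clear if $|A'\cap B'|\geq\varepsilon n/8$. Otherwise at least $2\theta dn$
edges leave $A'$, and at least $\theta dn$ of them end in $B'$. With
probability at least $\sigma^2/8$, both ends of a given edge survive and have
at most $D$ surviving neighbors. Among such edges, a greedy matching contains
at least a $1/(2D)$ fraction, and the claim follows. Changing the fate of one
vertex changes $\nu$ by at most one. The variance form of the bounded
differences inequality \cite{McD} therefore gives
\[
\Prob{\nu<\theta\sigma n/32}\leq e^{-\Omega(\sigma n)}.
\]

Let $k$ be a large constant, and form $T\subseteq\hV$ by including each
survivor independently with probability $k/D$. With probability $1-o(1)$ we
have $|T|=o(\sigma n)$. Given $T$, the other vertices survive independently
with probability at least $\sigma/2$. Write $\Gamma(U)$ for the set of all
vertices with a neighbor in $U$. A union bound over $4^{|T|}$ pairs shows that,
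with probability $1-o(1)$,
\begin{equation}\label{e:nu}
\nu\geq\theta\sigma n/32\quad\hbox{for every balanced pair }
\Gamma(A_0),\Gamma(B_0)\hbox{ with }A_0,B_0\subseteq T.
\end{equation}

Now fix a set $\hV$ that satisfies \eqref{e:typ} and has a split. Counting edges
and using \eqref{e:typ}, at least $\varepsilon n/3$ vertices of $G$ have at
least $\varepsilon D/2$ neighbors in $A$, and likewise for $B$. Also, at most
$(4\zeta+o(1))n$ vertices have fewer than $D/2$ neighbors in $A\cup B$. A given
set of at least $\varepsilon D/2$ survivors misses $T$ with probability at most
$e^{-\varepsilon k/2}$. So, if $k$ is large enough, the pair
$\Gamma(A\cap T),\Gamma(B\cap T)$ is balanced with probability at least $1/2$.

The survivors in these two sets lie in $A\cup S$ and $B\cup S$ respectively.
Every path counted by $\nu$ therefore meets $S$, so $\nu\leq\zeta\sigma n$. Thus
\eqref{e:nu} fails with conditional probability at least $1/2$, and the lemma
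follows.
\end{proof}

Assume that \eqref{e:typ} holds and that there is no split. Remove from $\hG$
the vertices of degree above $d'=(1+\varepsilon)D$. By \eqref{e:typ}, this
removes $o(\sigma n)$ vertices and $o(D\sigma n)$ edges. Then, as long as the
current graph is not a $(\zeta/2)$-expander, remove a set that witnesses this.

At every stage, the union $U$ of these sets has at most $\zeta|U|/2$ neighbors
in the current graph. If $|U|$ ever reached $\varepsilon\sigma n$, then at the
first such time we would have $|U|\leq0.6\sigma n$. Taking $A=U$, and letting
$S$ consist of those neighbors and the vertices of high degree, would give a
split.

The process therefore ends with a $(\zeta/2)$-expander on at least
$(1-2\varepsilon)|\hV|$ vertices. Its maximum degree is at most $d'$, and its
average degree is at least $(1-4\varepsilon)d'$. For large $D$, Proposition
\ref{p:vertex} and Theorem \ref{t:route}, applied with no deletions, give a
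cycle of length at least $(1-203\varepsilon)|\hV|$. Rescaling $\varepsilon$
proves Theorem \ref{t:sparse}.\qed

\section{Concluding remarks and open problems}\label{s:conc}
We have shown that short, evenly spread walks at every scale up to $b_*$,
together with a chain at that scale, force an almost spanning cycle in a regular
graph of large degree. The conclusion withstands random vertex deletions, and
the required degree does not grow with $n$.

The Lov\'asz conjecture itself is not settled here. Our cycle leaves most of
the reserved network unused, so Hamiltonicity would need an absorption argument.
For small degrees we get only a linear bound, and the compactness argument gives
no explicit constant. It would be very interesting to obtain cycles of length
$(1-o(1))n$ in connected cubic vertex-transitive graphs.

It is also natural to ask whether Theorem \ref{t:sparse} holds under the weak
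edge expansion of Theorem \ref{t:main}. By Theorem \ref{t:route}, it would be
enough to find a nearly regular, almost spanning, routable subgraph of $\hG$.
Finally, we have not optimized the exponent $c$. What is the weakest
isoperimetric inequality that forces an almost spanning cycle in regular graphs
of large constant degree?

\end{document}
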